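\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\operatorname{wt}}

\title{Private Information Retrieval below the Square Root\\ with Rate-One Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $\varepsilon>0$ we construct an information-theoretic private information retrieval scheme with a constant number of servers, in which a server stores $o(n)$ bits besides the $n$-bit database and answers in time $O(n^{\varepsilon})$. Earlier schemes with a constant number of servers and $n^{1+o(1)}$ storage all take time more than $\sqrt n$.
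\end{abstract}

\section{Introduction}

Given a database $z\in\{0,1\}^n$ held by $s$ servers, a \emph{private information retrieval scheme} (PIR scheme) lets a user learn a bit $z_i$ by sending one query to each server \cite{CGKS}. The scheme is \emph{$t$-private} if the joint distribution of any $t$ queries does not depend on $i$, and its \emph{work} is the number of stored bits that a server reads. Here correctness and privacy are always perfect, and no computational assumption is made.

Beimel, Ishai and Malkin \cite{BIM} showed that linear work is necessary if the servers store only $z$. They allowed the servers to compute \emph{extra bits} from $z$ in advance, and reached work $n^{1/s+\varepsilon}$ with polynomially many extra bits. The schemes of \cite{GLMDS,LLFMP} bring the exponent of the storage close to $1$ for large $s$, but it exceeds $1$ for each fixed $s$.

Much less is known when $s$ is fixed and the storage is $n^{1+o(1)}$. The first schemes with work $n^{1-\Omega(1)}$ in this range are due to Henzinger and Ragavan \cite{HR1}, who obtained $n^{0.82}$ with two servers. In \cite{HR2} they reduced the storage to $n+1$ bits, with a different encoding of $z$ on each server. The work there is $n^{0.74}$ for three servers, $n^{0.61}$ for ten, and $n^{\theta(s)}$ in general, where
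\begin{equation}\label{known}
\theta(s)=\frac12+\frac{0.255+o(1)}{\log s}\qquad (s\to\infty).
\end{equation}
Logarithms are to base $2$. These are the best bounds we know of, and they stay above $\sqrt n$ however many servers are used. Thus it has been open whether a constant number of servers with quasilinear storage can achieve work $n^{\varepsilon}$, or even $n^{0.49}$.

We show that they can. Like many PIR schemes, ours follows Woodruff and Yekhanin \cite{WY}: the user recovers a polynomial along a random curve from its derivatives at the points sent to the servers. The difficulty is that a table of all these derivatives is too large to store. We store only some of them, and compute the others from a few lines. For example, if $H(w)$ is the coefficient of $Z^2$ in $g(a+Zw)$, for a polynomial $g$ in two variables, then
$$
\frac{\partial^2 g}{\partial x_1\partial x_2}(a)=H(1,1)-H(1,0)-H(0,1).
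$$
So this derivative is determined by three lines through $a$, and the rest of the plane need not be read. The multiplicity codes of Kopparty, Saraf and Yekhanin \cite{KSY} allow such a computation at a rate close to $1$. We use one of them, of constant length, in each of $\Theta(\log n)$ tensor factors. The loss of rate would then accumulate, and we prevent this by letting a small fraction of the factors be unconstrained.

In general, we obtain a $t$-private scheme with $s$ servers, $n^{1-\Omega(1)}$ extra bits and work $O(n^{\varepsilon})$, where
\begin{equation}\label{new}
\varepsilon=O\left(\frac{\log\log s+\log t}{\log s}\right)
\end{equation}
(Theorem \ref{main}, Corollary \ref{bound}). All servers store the same string, which contains $z$ itself. The communication and the running times of the servers and of the user are also $O(n^\varepsilon)$. Multiplicity codes were applied to PIR before by Augot, Levy-dit-Vehel and Shikfa \cite{ALS}. They use a single code of growing length, with one server for each element of the field.

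Here is the plan of the paper. In Section 2 we define the code that the servers store. It is a generalized concatenated code in the spirit of Blokh and Zyablov \cite{BZ}. Lemma \ref{star} computes the missing derivatives in one factor, and Lemma \ref{expand} shows that the unconstrained factors do little harm.

Section 3 contains the scheme. Theorem \ref{identity} writes each symbol of a codeword as a sum of terms, one for each server, and each term involves few symbols. Counting them gives \eqref{new}.

In Section 4 we compare \eqref{new} with the known lower bounds. We also explain why a different choice of our parameters cannot improve its order in $s$.

\section{A code of high rate}

Fix integers $r\ge2$ and $t\ge1$, and put
$$
\mu=r^3,\qquad k=(rt+1)\mu .
$$
Fix also a power $q$ of $2$ with $q\ge k$, and let $\F$ be the field with $q$ elements. In Sections 2 and 3, implied constants may depend on $q$, $r$ and $t$. We write $[m]=\{1,\dots,m\}$.

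The Hasse derivatives $g^{(\alpha)}$ of $g\in\F[x_1,\dots,x_r]$ are defined by
$$
g(x+w)=\sum_{\alpha\in\mathbb N^r}g^{(\alpha)}(x)\,w^\alpha .
$$
They satisfy $(g^{(\alpha)})^{(\beta)}=\binom{\alpha+\beta}{\alpha}g^{(\alpha+\beta)}$. Let
$$
A=\{\alpha\in\mathbb N^r:|\alpha|<\mu\},\qquad X=\F^r\times A,\qquad J=|A|,\qquad B=|X|=q^rJ .
$$
Let $P$ be the space of polynomials in $r$ variables of total degree less than $\mu q$. For $g\in P$, define $\ev(g)\in\F^X$ by $\ev(g)(a,\alpha)=g^{(\alpha)}(a)$. The image $C=\ev(P)$ is a multiplicity code. The first lemma is standard \cite{KSY}.

\begin{lemma}\label{rate}
The map $\ev$ is injective, and $\dim C\ge\bigl(1-\frac1{2r}\bigr)B$.
\end{lemma}

\begin{proof}
By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the multiplicities of a nonzero polynomial $g$ at the points of $\F^r$ add up to at most $q^{r-1}\deg g$. If $g\in P$ and $\ev(g)=0$, then they add up to at least $\mu q^r$, so $g=0$. Hence
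$$
\frac{\dim C}{B}=\frac{\binom{\mu q+r-1}{r}}{q^r\binom{\mu+r-1}{r}}
=\prod_{i=0}^{r-1}\frac{\mu q+i}{q(\mu+i)}
\ge\prod_{i=0}^{r-1}\Bigl(1-\frac i\mu\Bigr)\ge1-\frac{r^2}{2\mu}=1-\frac1{2r}. \qedhere
$$
\end{proof}

We say that a linear functional on $\F^X$ is \emph{supported on} $N\subset X$ if it depends only on the coordinates in $N$, and similarly for other index sets. Fix a set $\Sigma\subset\F$ with $k$ elements. The \emph{star} of a point $a\in\F^r$ is
$$
N(a)=\{(a+\lambda w,\alpha):\ \lambda\in\F,\ w\in\Sigma^r,\ \alpha\in A\}\subset X .
$$
Since $J\le\mu^r\le k^r$, we have
\begin{equation}\label{starsize}
|N(a)|\le qk^{2r}.
\end{equation}
The next lemma uses the local correction argument of \cite{KSY} to compute derivatives of higher order than those stored.

\begin{lemma}\label{star}
Let $a\in\F^r$ and $|\beta|<k$. There is a linear functional $\varphi$ on $\F^X$, supported on $N(a)$, such that $\varphi(\ev(g))=g^{(\beta)}(a)$ for all $g\in P$.
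\end{lemma}

\begin{proof}
For $w\in\Sigma^r$, the polynomial $g_w(Z)=g(a+Zw)$ has degree less than $\mu q$. For every $\lambda\in\F$ we have
$$
g_w(Z)\equiv\sum_{\alpha\in A}g^{(\alpha)}(a+\lambda w)\,w^\alpha(Z-\lambda)^{|\alpha|}\pmod{(Z-\lambda)^\mu}.
$$
By the Chinese remainder theorem, every coefficient of $g_w$ is therefore a fixed linear combination of the coordinates of $\ev(g)$ in $N(a)$.

Let $e=|\beta|$. The coefficient of $Z^e$ in $g_w$ is the value at $w$ of the form
$$
H_e(w)=\sum_{|\beta'|=e}g^{(\beta')}(a)\,w^{\beta'} .
$$
This form has degree less than $k=|\Sigma|$ in each variable. So its coefficient $g^{(\beta)}(a)$ is a fixed linear combination of its values on $\Sigma^r$.
\end{proof}

Now we pass to $m$ factors. Choose an information set $I\subset X$ of $C$, that is, a set such that the restriction $C\to\F^I$ is bijective. For $x\in I$, let $u_x\in C$ be the codeword that is $1$ at $x$ and $0$ on the rest of $I$. For $x\notin I$, let $u_x\in\F^X$ be the unit vector at $x$. The vectors $u_x$ form a basis of $\F^X$.

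We identify $\F^{X^m}$ with $(\F^X)^{\otimes m}$. For $y=(y_1,\dots,y_m)\in X^m$, put
$$
u_y=u_{y_1}\otimes\cdots\otimes u_{y_m},\qquad \wt(y)=|\{l\in[m]:y_l\notin I\}| .
$$
The code stored by the servers is
$$
\CC=\operatorname{span}\{u_y:y\in Y\},\qquad\text{where }\ Y=\{y\in X^m:\wt(y)\le m/r\}.
$$

\begin{lemma}\label{info}
The set $Y$ is an information set of $\CC$, and
$$
|X^m\setminus Y|\le B^m\exp\Bigl(-\frac m{6r}\Bigr).
$$
The codeword with given values on $Y$ can be computed with $O(mB^m)$ field operations.
\end{lemma}

\begin{proof}
If $u_x(x')\ne0$ and $x'\neq x$, then $x\in I$ and $x'\notin I$. Hence $u_y(y)=1$, and $u_y(y')\ne0$ with $y'\ne y$ implies $\wt(y')>\wt(y)$. Let $U$ be the matrix with columns $u_x$. We have shown that $U^{\otimes m}$ is unitriangular when $X^m$ is ordered by weight. So is its $Y\times Y$ block, which proves the first claim.

By triangularity, the inverse of this block is the $Y\times Y$ block of $(U^{-1})^{\otimes m}$. To encode, extend the given values by zero, apply $(U^{-1})^{\otimes m}$, set the coordinates outside $Y$ to zero, and apply $U^{\otimes m}$. Applied one factor at a time, each tensor power costs $O(mB^m)$ operations.

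Finally, let $y\in X^m$ be uniformly random. By Lemma \ref{rate}, each $y_l$ lies outside $I$ with probability at most $1/(2r)$. Markov's inequality for $2^{\wt(y)}$ gives
$$
\Pr[\wt(y)>m/r]\le 2^{-m/r}\Bigl(1+\frac1{2r}\Bigr)^m\le\exp\Bigl(-\bigl(\ln2-\tfrac12\bigr)\frac mr\Bigr)\le\exp\Bigl(-\frac m{6r}\Bigr). \qedhere
$$
\end{proof}

A formula that is valid on $C$, such as the one in Lemma \ref{star}, need not be valid in a given factor of $\CC$. It suffices, however, to correct it in a few factors at a time.

\begin{lemma}\label{expand}
For $l\in[m]$, let $\psi_l$ and $\varphi_l$ be linear functionals on $\F^X$ that agree on $C$. Then on $\CC$ we have
\begin{equation}\label{ball}
\bigotimes_{l=1}^m\psi_l=\sum_{T\subset[m],\ |T|\le m/r}\ \bigotimes_{l=1}^m\chi_{T,l},
\qquad
\chi_{T,l}=\begin{cases}\psi_l-\varphi_l&\text{if }l\in T,\\ \varphi_l&\text{if }l\notin T.\end{cases}
\end{equation}
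\end{lemma}

\begin{proof}
Expanding $\psi_l=(\psi_l-\varphi_l)+\varphi_l$ gives the same formula with a sum over all $T\subset[m]$. Let $|T|>m/r$ and $y\in Y$. Some $l\in T$ has $y_l\in I$. Then $u_{y_l}\in C$ is annihilated by $\psi_l-\varphi_l$, so the term indexed by $T$ vanishes on $u_y$.
\end{proof}

\section{An upper bound}

A query will be a tuple $a=(a_1,\dots,a_m)$ of points of $\F^r$. A server that receives it reads the coordinates in
$$
W(a)=\bigl\{y\in X^m:\ y_l\notin N(a_l)\text{ for at most }3m/r\text{ indices }l\bigr\}.
$$
This set depends on nothing but $a$. There will be one server for each $\lambda\in\F^*=\F\setminus\{0\}$.

\begin{thm}\label{identity}
Let $y\in X^m$, and write $y_l=(p_l,\alpha_l)$. For $l\in[m]$, let $\gamma_l\in\F[Z]^r$ be a curve of degree at most $t$ with $\gamma_l(0)=p_l$. Put $a^\lambda=(\gamma_1(\lambda),\dots,\gamma_m(\lambda))$. Then there are linear functionals $\Lambda_\lambda$, supported on $W(a^\lambda)$, such that
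\begin{equation}\label{decode}
f(y)=\sum_{\lambda\in\F^*}\Lambda_\lambda(f)\qquad\text{for all }f\in\CC .
\end{equation}
\end{thm}

\begin{proof}
For $x\in I$, let $g_x\in P$ be the polynomial with $\ev(g_x)=u_x$. Define linear maps $\Psi_l:\F^X\to\F[Z]$ on the basis $(u_x)$ by
$$
\Psi_l(u_x)=\begin{cases}g_x^{(\alpha_l)}(\gamma_l(Z))&\text{if }x\in I,\\ u_x(y_l)&\text{if }x\notin I.\end{cases}
$$
All values of $\Psi_l$ have degree less than $t\mu q$. In both cases, the value of $\Psi_l(u_x)$ at $Z=0$ is $u_x(y_l)$. By linearity,
\begin{equation}\label{onC}
\Psi_l(\ev(g))=g^{(\alpha_l)}(\gamma_l(Z))\qquad\text{for all }g\in P.
\end{equation}
Let $\Psi:\F^{X^m}\to\F[Z]$ be the linear map that sends $v_1\otimes\cdots\otimes v_m$ to $\prod_l\Psi_l(v_l)$, and put $R=\Psi(f)$. Then
$$
\deg R<mt\mu q,\qquad R(0)=f(y).
$$

Let $M=2mt\mu$, so that $(q-1)M\ge mt\mu q$. By the Chinese remainder theorem, $R$ is determined by its residues modulo $(Z-\lambda)^M$ for $\lambda\in\F^*$. Hence $R(0)$ is a fixed linear combination of the coefficients of $Z^j$ in $R(\lambda+Z)$, for $\lambda\in\F^*$ and $j<M$. It remains to show that, for $f\in\CC$, each such coefficient is given by a functional supported on $W(a^\lambda)$.

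Fix $\lambda$, and write $a_l=\gamma_l(\lambda)$. Let $\Psi_{l,e}(v)$ be the coefficient of $Z^e$ in $\Psi_l(v)(\lambda+Z)$. The coefficient of $Z^j$ in $R(\lambda+Z)$ is
\begin{equation}\label{leibniz}
\sum_{e_1+\cdots+e_m=j}\bigl(\Psi_{1,e_1}\otimes\cdots\otimes\Psi_{m,e_m}\bigr)(f).
\end{equation}
Fix one term of this sum. Call $l$ \emph{large} if $e_l>rt\mu$, and \emph{small} otherwise. Since $j<M$, at most $M/(rt\mu)=2m/r$ indices are large.

Suppose that $l$ is small. Write $\gamma_l(\lambda+Z)=a_l+\Delta(Z)$, so that $\Delta(0)=0$. By \eqref{onC},
$$
\Psi_l(\ev(g))(\lambda+Z)=\sum_{\beta}\binom{\alpha_l+\beta}{\alpha_l}\,g^{(\alpha_l+\beta)}(a_l)\,\Delta(Z)^\beta .
$$
Only the terms with $|\beta|\le e_l$ contribute to the coefficient of $Z^{e_l}$, and for these we have $|\alpha_l+\beta|<\mu+rt\mu=k$. By Lemma \ref{star}, there is a functional $\varphi_l$ supported on $N(a_l)$ that agrees with $\Psi_{l,e_l}$ on $C$. If $l$ is large, we simply take $\varphi_l=\Psi_{l,e_l}$.

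Now apply Lemma \ref{expand} with $\psi_l=\Psi_{l,e_l}$. In the term of \eqref{ball} indexed by $T$, the $l$-th factor is supported on $N(a_l)$ unless $l$ is large or $l\in T$. There are at most $2m/r+m/r$ such indices. So every term is supported on $W(a^\lambda)$, as required.
\end{proof}

Next we count the symbols that are read and the terms in the proof. Time is measured on a random access machine with words of $O(\log n)$ bits, and $B^m$ will be at most $n$. Put
$$
\eta=\frac4r+\frac{3\log k}{\log q}.
$$

\begin{lemma}\label{count}
For every $a$ we have $|W(a)|\le B^{\eta m}$. Given $y$, the curves $\gamma_l$ and the restrictions of $f$ to the sets $W(a^\lambda)$, the right side of \eqref{decode} can be computed in time $m^{O(1)}B^{\eta m}$.
\end{lemma}

\begin{proof}
The set $W(a)$ is a union of at most $2^m$ product sets. In each of them at most $3m/r$ factors are equal to $X$, and the others are stars. By \eqref{starsize},
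$$
|W(a)|\le\bigl(2qk^{2r}B^{3/r}\bigr)^m .
$$
The number of tuples $(e_1,\dots,e_m)$ with sum less than $M$ is at most
$$
\binom{M+m}{m}\le\bigl(3(2t\mu+1)\bigr)^m\le(3k)^m .
$$
Each tuple gives at most $2^m$ terms in \eqref{ball}, and each term is a sum over a product set contained in $W(a^\lambda)$. The functionals on a single factor are computed in constant time, and the interpolation of $R$ takes time $m^{O(1)}$. The total time is therefore at most
$$
m^{O(1)}\bigl(12qk^{2r+1}B^{3/r}\bigr)^m .
$$
Since $k\ge24$ and $r\ge2$, we have $12k^{2r+1}\le k^{3r}$. Since $B\ge q^r$, we have $q\le B^{1/r}$ and $k^{3r}\le B^{3\log k/\log q}$. Thus $12qk^{2r+1}B^{3/r}\le B^\eta$, and both claims follow.
\end{proof}

\begin{thm}\label{main}
Let $r\ge2$ and $t\ge1$, let $k=(rt+1)r^3$, and let $q\ge k$ be a power of $2$. Put
$$
\varepsilon=\frac5r+\frac{3\log k}{\log q},\qquad c=\frac1{12r\ln B}.
$$
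For all sufficiently large $n$ there is a $t$-private PIR scheme with $q-1$ servers and the following properties.
\begin{enumerate}
\item Every server stores the database and the same $O(n^{1-c})$ extra bits. They are computed in time $n(\log n)^{O(1)}$.
\item Each query is uniformly distributed on a set with at most $n$ elements.
\item A server answers by reading and sending $O(n^\varepsilon)$ stored bits. The servers and the user run in time $O(n^\varepsilon)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $m$ be the largest integer with $B^m\le n^{1-1/r}$. For large $n$, Lemma \ref{info} gives $|Y|\ge B^m/2$. An element of $\F$ holds exactly $\log q$ bits. Cut the database into $L$ pieces of $|Y|\log q$ bits, padding the last one with zeros. Then
$$
L=O(n^{1/r}),\qquad LB^m=O(n).
$$
By Lemma \ref{info}, each piece is the restriction to $Y$ of a unique codeword of $\CC$. The extra bits are the symbols of these $L$ codewords outside $Y$. Since $m\ge\frac12\log_Bn-1$, their number is
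$$
O\bigl(LB^m\exp(-m/(6r))\bigr)=O(n^{1-c}).
$$
We order the elements $y$ of $Y$, and those of its complement, first by $\wt(y)$, then by the set $\{l:y_l\notin I\}$, and then lexicographically. The address of a symbol can then be computed in time $m^{O(1)}$. Together with Lemma \ref{info}, this proves (1).

Suppose that the desired bit is part of the symbol at position $y\in Y$ in one of the pieces, and write $y_l=(p_l,\alpha_l)$. The user chooses independent uniform vectors $v_{l,1},\dots,v_{l,t}\in\F^r$ for every $l\in[m]$, and sets
$$
\gamma_l(Z)=p_l+v_{l,1}Z+\cdots+v_{l,t}Z^t .
$$
Server $\lambda$ receives $a^\lambda=(\gamma_1(\lambda),\dots,\gamma_m(\lambda))$. It returns the restrictions of all $L$ codewords to $W(a^\lambda)$. The user applies \eqref{decode} to the piece that contains the desired bit.

If $\lambda_1,\dots,\lambda_t$ are distinct and nonzero, then the matrix $(\lambda_i^{\,j})_{i,j\in[t]}$ is invertible. Hence any $t$ queries are independent and uniform on $\F^{rm}$, whatever the desired bit is. This proves $t$-privacy, and also (2), because $q^{rm}\le B^m\le n$.

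The set $W(a^\lambda)$ can be listed in time $m^{O(1)}$ per element, by running over the possible sets $\{l:y_l\notin N(a_l)\}$. By Lemma \ref{count}, the work and all running times are at most
$$
L\cdot m^{O(1)}B^{\eta m}\le n^{1/r+(1-1/r)\eta}(\log n)^{O(1)}=O(n^{1/r+\eta})=O(n^{\varepsilon}). \qedhere
$$
\end{proof}

Choosing $r=\log q$ gives the bound announced in the introduction.

\begin{cor}\label{bound}
Fix $s,t\ge1$, and put $\kappa=\lfloor\log(s+1)\rfloor$. There is a $t$-private PIR scheme with $s$ servers and $n^{1-\Omega(1)}$ extra bits whose work, communication and running times are $O(n^{\varepsilon(s,t)})$, where
$$
\varepsilon(s,t)=\frac{12\log\kappa+3\log t+8}{\kappa}.
$$
In particular, for every $\varepsilon>0$ and every $t$, a constant number of servers achieves work $O(n^\varepsilon)$ with $n+o(n)$ bits of storage each.
\end{cor}

\begin{proof}
If $\varepsilon(s,t)\ge1$, the user downloads the whole database. Otherwise $\kappa>8$, and we take $q=2^\kappa$ and $r=\kappa$. Then $k\le2t\kappa^4$, so
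$$
\frac5r+\frac{3\log k}{\log q}\le\frac{5+3(1+\log t+4\log\kappa)}{\kappa}=\varepsilon(s,t)<1 .
$$
This also shows that $k\le q$. Apply Theorem \ref{main} to $q-1$ of the $s$ servers.
\end{proof}

\begin{rmk}
The schemes of \cite{HR2} store $n+1$ bits on each server, and different servers store different strings. In that model we can go below $n$ bits. Replace each server by two, which receive the same query and hold one half of the stored string each. A coalition of $t$ servers still sees at most $t$ queries. So $2s$ servers, each storing $(\frac12+o(1))n$ bits, achieve work $O(n^{\varepsilon(s,t)})$.
\end{rmk}

\section{A lower bound}

Two known arguments limit how far Theorem \ref{main} can be improved. First, if the servers store the database and $b\ge1$ extra bits, then their expected total work is $\Omega(n/b)$ \cite{BIM}. So a constant number of servers with work $O(n^{\varepsilon})$ needs $\Omega(n^{1-\varepsilon})$ extra bits, and the saving $c$ in Theorem \ref{main} must tend to $0$ with $\varepsilon$.

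Second, the number of servers must grow as $\varepsilon\to0$ if the queries are as short as ours. This is the sampling argument of Katz and Trevisan \cite{KT}, which we recall in the form needed here.

\begin{prop}\label{KT}
Consider a PIR scheme with $s$ servers in which each query is uniform on a set of size $Q\ge s$, and each answer is a string of $\ell$ bits determined by the query and the database. Then
$$
\ell\ge\frac{n}{2s^{1+1/s}\,Q^{1-1/s}} .
$$
In particular, $\ell=\Omega(n^{1/s})$ if $s$ is fixed and $Q\le n$.
\end{prop}

\begin{proof}
Take the $sQ$ pairs (server, query) as vertices. The tuples of queries that can occur for an index $i$ are the edges of a hypergraph, and the answers on any edge determine $z_i$. The vertices of a maximal matching meet every edge, while each vertex is queried with probability $1/Q$. So the matching has at least $Q/s$ edges.

Keep each vertex independently with probability $p=(s/Q)^{1/s}$. For each $i$, some edge of its matching is kept with probability at least $1-(1-p^s)^{Q/s}>1/2$. The answers on a set $S$ of vertices determine at most $\ell|S|$ bits of the database. Taking expectations gives $n/2\le\ell\,psQ$.
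\end{proof}

For schemes with $o(n)$ extra bits and uniform queries from at most $n$ possibilities, the best exponent of the answer length and the work therefore lies between $1/s$ and $O(\log\log s/\log s)$. We do not know its order. Nor do we know whether longer queries allow one fixed number of servers to serve for every $\varepsilon$.

Our constants are large and have not been optimized. Corollary \ref{bound} gives $\varepsilon(s,1)<1/2$ for $s\ge2^{200}$, and it does not improve on \cite{HR1,HR2} for small $s$. The order of the exponent, on the other hand, is the true one for this construction.

\begin{prop}
For every choice of $r$, $t$ and $q$ as in Section 2, we have $|W(a)|\ge B^{\delta m}$ with $\delta=\Omega(\log\log q/\log q)$, where the implied constant is absolute.
\end{prop}

\begin{proof}
A star contains all $J$ symbols at each point of a line, so $|W(a)|\ge(qJ)^m$. We have $J\ge(\mu/r)^r=r^{2r}$ and $r\le q$. Hence
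$$
\frac{\log(qJ)}{\log(q^rJ)}\ge\frac{\log q+2r\log r}{r\log q+2r\log r}\ge\frac13\Bigl(\frac1r+\frac{2\log r}{\log q}\Bigr).
$$
The claim follows from the first summand if $r\le\sqrt{\log q}$, and from the second otherwise.
\end{proof}

\end{document}
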